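# On the Lie algebra generated by moduli spaces of bundles on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the homology of the moduli spaces of parabolic Higgs bundles on a curve is generated, under Joyce's wall-crossing bracket and cap products, by the fundamental classes of moduli spaces of parabolic bundles. This gives a complete recursive description of the relations in the cohomology rings of Higgs moduli spaces in every rank. It also determines the Lie algebra generated by Joyce's classes of semistable bundles. Its root spaces have dimension $A_{g,r}(1)$, where $A_{g,r}$ is the Kac polynomial of the $g$-loop quiver, and their Chern filtration gives every coefficient of $A_{g,r}$. In coprime degree the components of the global nilpotent cone form a basis, so each of them satisfies the Virasoro constraints.

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$. Joyce [Jo] attaches to the semistable bundles of rank $r$ and degree $d$ a class $[M_{r,d}]$ in a Lie algebra built from the homology of the stack of bundles. In coprime degree this class records the intersection numbers computed by Jeffrey–Kirwan [JK]. Moreira [Mo], following Szenes–Trapeznikova [ST], reconstructs these classes and their parabolic analogues from wall-crossing and affine Weyl symmetry.

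Which Lie algebra do they generate? For an acyclic quiver the corresponding classes lie in the Kac–Moody algebra [GJT], whose root multiplicities are the constant terms of Kac polynomials [Ha]. For a curve, Schiffmann [Sc] proposed an analogous Lie algebra, whose multiplicities should count the components of the global nilpotent cone. We prove that Joyce's classes generate a Lie algebra with these multiplicities. More generally, wall-crossing for bundles produces exactly the homology of the moduli spaces of Higgs bundles.

### 1.1. Main results

Fix a set $S\subset C$ of $s$ points. Let $\mathcal M_{r,d}$ be the stack of bundles with a full flag at each point of $S$, and put
$$\mathbf V_{r,d}=H_*(\mathcal M^{\rm rig}_{r,d}),\qquad \mathbb D_{r,d}=H^*(\mathcal M^{\rm rig}_{r,d}),\qquad n=r^2(g-1)+1+s\tbinom r2 .$$
Coefficients are rational throughout. For regular weights $c$, let $M(c)=M_{r,d}(c)$ and $\mathsf H(c)=\mathsf H_{r,d}(c)$ be the moduli spaces of stable parabolic bundles and Higgs bundles. They have dimensions $n$ and $2n$.

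Forgetting the Higgs field gives a map $H_*(\mathsf H(c))\to\mathbf V_{r,d}$. It is injective because $H^*(\mathsf H(c))$ is tautologically generated. Call its image $\mathcal H_{r,d}$.

**Theorem A.** *Let $S\neq\emptyset$.*

1. *The subspaces $\mathcal H_{r,d}$ do not depend on $c$.*
2. *They form the smallest collection of subspaces which contains the classes $[M_{r,d}(c)]$ and is closed under brackets and cap products.*
3. *The iterated brackets of the classes $[M_{r',d'}(c')]$ of total type $(r,d)$ span $H_{2n}(\mathsf H_{r,d}(c))$. The irreducible components of the nilpotent cone are a basis of this span.*

Dually, we obtain all relations among tautological classes on Higgs moduli spaces. For rank 2 without flags these were found by Hausel–Thaddeus [HT]. Given a decomposition of the topological type into two parts, let $D(z)$ be the value of $D$ on $(W_1\otimes\lambda)\oplus W_2$, where $c_1(\lambda)=z$. Let $e(z)$ be the Euler class of the fibre of $\mathcal Hom(V_2,V_1)\otimes\lambda$ at a point of $C$, where $V_k$ is the bundle underlying $W_k$.

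**Corollary B.** *Let $S\ne\emptyset$. A class $D\in\mathbb D_{r,d}$ vanishes on $\mathsf H(c)$ if and only if*

1. *it vanishes on $M(c)$, and*
2. *for every decomposition, $e(z)^{2g-2+s}$ divides $D(z)$ in $H^*(\mathsf H_{r_1,d_1}\times\mathsf H_{r_2,d_2})[z]$.*

Relations without flags are reduced to this case in Section 6.

Now take $S=\emptyset$. Let $\mathfrak g=\bigoplus\mathfrak g_{r,d}$ be the Lie subalgebra generated by Joyce's classes $[M_{r,d}]$ for all $r\geq1$ and $d\in\mathbb Z$. The dual $\mathfrak g_{r,d}^\vee$ is a quotient of $\mathbb D_{r,d}$, so it inherits the Chern filtration. Let $A_{g,r}(q)$ count the absolutely indecomposable $r$-dimensional representations of the $g$-loop quiver over $\mathbb F_q$.

**Theorem C.** *Put $n_0=r^2(g-1)+1$.*

1. *For all $r$ and $d$,*
$$\sum_m\dim\big(\mathrm{gr}^C_m\,\mathfrak g_{r,d}^\vee\big)\,q^{m-n_0}=A_{g,r}(q).$$
2. *There is a Lie subalgebra $\mathfrak h\supset\mathfrak g$ such that the graded dimension of $\mathfrak h_{r,d}$ is independent of $d$ and its top degree part is $\mathfrak g_{r,d}$.*
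3. *If $\gcd(r,d)=1$, then $\mathfrak h_{r,d}$ is the homology of the moduli space of stable Higgs bundles, and the components of its nilpotent cone are a basis of $\mathfrak g_{r,d}$.*

The Newstead–Earl–Kirwan vanishing, in the form proved in [Mo, §8], corresponds to the lowest term $q^{r(g-1)+1}$ in (1).

**Corollary D.** *Suppose that $s=1$, or that $s=0$ and $\gcd(r,d)=1$. Every irreducible component $\Lambda$ of the nilpotent cone satisfies the Virasoro constraints of [Mo, §9]: $\int_\Lambda\mathsf L_{\mathrm{wt}_0}(D)=0$ for all descendents $D$.*

### 1.2. Rank 2 example

We have $A_{g,2}(q)=q^{2g-1}(1+q^2+\dots+q^{2g-2})$. So $[M_{2,1}]$ and the brackets $\big[[\mathrm{Pic}^k],[\mathrm{Pic}^{1-k}]\big]$, $k\in\mathbb Z$, span a space of dimension $g$. The $g$ components of the nilpotent cone are a basis of it.

### 1.3. The proof and earlier work

The complex which defines Joyce's bracket is the Ext complex of *Higgs* bundles. A bracket is therefore the class of a projective bundle of Higgs extensions, and this gives one inclusion in Theorem A. For the other, we stratify the nilpotent cone by the kernels of the powers of the Higgs field. Simple reflections of the affine Weyl group raise the degrees of these kernels until the stratum becomes unstable. Changing the weights along the way costs only brackets.

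The combination of wall-crossing, Hecke modifications and an auxiliary puncture comes from [ST, Mo]. Wall-crossing for parabolic Higgs bundles is due to Thaddeus [Th], and our specialization argument is modelled on Springer theory [CG]. The stratification adapts [GHS, MS, Bo].

The closest generation statement is that of Sala–Schiffmann [SS], for the associative cohomological Hall algebra of Higgs sheaves. A BPS Lie algebra for symplectic surfaces is constructed in [DHKSV]; we do not compare its bracket with Joyce's. The count of components in coprime degree is due to Schiffmann and Mellit, see [Sc, Se]. Proposition 7.1 is a case of Hausel's purity conjecture, for which see [SV]. We derive it from known theorems and claim no novelty for it.

## 2. Preliminaries

### 2.1. Parabolic bundles and the bracket

Write $F^x_1\subset\dots\subset F^x_r=V_x$ for the flag at $x\in S$, and put $L_{x,i}=F^x_i/F^x_{i-1}$ and $t_{x,i}=c_1(L_{x,i})$. The ring $H^*(\mathcal M_{r,d})$ is generated by the $t_{x,i}$ and the Künneth components $\mathrm{ch}_k(\gamma)$ of the Chern character of the universal bundle $\mathcal V$. Giving these Chern degrees $1$ and $k$ defines the Chern filtration $C_\bullet$. When $S\neq\emptyset$ we fix $p\in S$.

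A subbundle $V'$ has index sets $J^x=\{i:V'_x\cap F_i^x\ne V'_x\cap F^x_{i-1}\}$. For weights $0<c_{x,1}<\dots<c_{x,r}<1$, its slope is
$$\Big(\deg V'-\sum_x\sum_{i\in J^x}c_{x,i}\Big)\Big/\operatorname{rk}V'.$$

A *decomposition* consists of splittings $r=r_1+r_2$, $d=d_1+d_2$ and $\{1,\dots,r\}=J_1^x\sqcup J_2^x$, with $|J^x_k|=r_k>0$. Its *wall* is the hyperplane on which the two slopes agree. Distinct unordered decompositions have distinct walls. Weights lying on no wall are *regular*. For $S=\emptyset$, regularity means $\gcd(r,d)=1$.

Each decomposition gives a bracket $\mathbf V_{r_1,d_1}\otimes\mathbf V_{r_2,d_2}\to\mathbf V_{r,d}$, defined through the complex
$$\Theta=\mathrm{RHom}(W_1,W_2)^\vee+\mathrm{RHom}(W_2,W_1)$$
(see [Mo, §3]). By Serre duality and Riemann–Roch, $-\mathrm{ch}\,\Theta$ is $2g-2+s$ times the Chern character of a fibre of $\mathcal Hom(V_2,V_1)$. Therefore
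$$\int_{[a_1,a_2]}D=\pm\operatorname{Res}_z\int_{a_1\times a_2}\frac{D(z)}{e(z)^{2g-2+s}}.\tag{1}$$
Here $\operatorname{Res}_z$ is the coefficient of $z^{-1}$ in the expansion at infinity, and the $a_k$ are lifted arbitrarily to the unrigidified stacks. The sign will play no role.

If $S\neq\emptyset$, we pick $i\in J_1^p$ and $j\in J_2^p$ and use the lifts on which $L_{p,i}$ and $L_{p,j}$ are trivial. Then
$$(t_{p,i}-t_{p,j})(z)=z.\tag{2}$$
With $m=(2g-2+s)r_1r_2$, the bracket raises homological degree by $2(m-1)$, and $n=n_1+n_2+m-1$.

### 2.2. Affine Weyl symmetry

The group $\Sigma_r^S$ acts on $\mathbb D_{r,d}$ by permuting the $t_{x,i}$. The Hecke modification $V\mapsto\ker(V\to V_x/F^x_{r-1})$ is an isomorphism $\mathcal M_{r,d}\to\mathcal M_{r,d-1}$. It rotates the indices at $x$, and it preserves stability, with or without a Higgs field, once the weights are rotated too.

Combining it with permutations gives operators $\tau_{x,i}$ which fix all the $t$'s and send $\mathrm{ch}\,\mathcal V$ to $\mathrm{ch}\,\mathcal V-e^{t_{x,i}}\cdot\mathsf{pt}$. Thus $\mathcal W=(\mathbb Z^r\rtimes\Sigma_r)^S$ acts on $\bigoplus_d\mathbf V_{r,d}$.

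The group $\mathcal W$ is transitive on decompositions with given $(r_1,r_2)$. Formula (1) shows that for $w\in\mathcal W$
$$w[a_1,a_2]=\pm[w_1a_1,w_2a_2],\tag{3}$$
where the right side uses the transformed decomposition and $w_1,w_2$ are the induced symmetries in ranks $r_1,r_2$.

### 2.3. Higgs bundles

A Higgs field is a map $\varphi:V\to V\otimes K_C(S)$ whose residues send $F^x_i$ into $F^x_{i-1}$. For regular $c$, the space $\mathsf H(c)$ is a fine moduli space, smooth and symplectic, with proper Hitchin map [Yo]. The scaling action shows that the inclusion of the nilpotent cone $\mathsf N(c)\subset\mathsf H(c)$ is an isomorphism on homology.

We use the following theorem of Hausel–Mellit–Minets–Schiffmann [HMMS, §8]. For $S=\emptyset$ its first assertion is due to Markman [Ma].

**Theorem 2.1.** *The map $\mathbb D_{r,d}\to H^*(\mathsf H(c))$ is surjective, and the Chern filtration equals the perverse filtration of the Hitchin map. Hence, by relative hard Lefschetz, some $\eta\in H^2$ induces isomorphisms $\eta^j:\mathrm{gr}^C_{n-j}H^k\to\mathrm{gr}^C_{n+j}H^{k+2j}$.*

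### 2.4. Pure homology

For a variety $Y$, let $P_k(Y)=W_{-k}H^{BM}_k(Y)$ be the lowest weight part of its Borel–Moore homology. We use three standard facts.

- For $Z\subset Y$ closed, the sequence $P_*(Z)\to P_*(Y)\to P_*(Y\setminus Z)\to0$ is exact.
- Proper surjections induce surjections on $P_*$.
- For smooth $Y$, Poincaré duality identifies $P_*(Y)$ with the pure cohomology $\bigoplus_k W_kH^k(Y)$.

These extend to quotient stacks by finite-dimensional approximation.

The homology of $\mathsf N(c)$ is pure, since $\mathsf N(c)$ is projective and $\mathsf H(c)$ is smooth. For closed $Y\subset\mathsf N(c)$, let $\langle Y\rangle\subset\mathbf V_{r,d}$ be the image of $H_*(Y)$. By strictness it is also the image of $P_*(Y)$. Consequently
$$\langle Y\cup Y'\rangle=\langle Y\rangle+\langle Y'\rangle,$$
and $\langle Y\rangle$ is the image of $H_*(\widetilde Y)$ for any projective $\widetilde Y$ surjecting onto $Y$.

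## 3. Wall-crossing for parabolic Higgs bundles

In Sections 3 to 5 we assume $s\geq2$ and $r\ge2$. Then no hyperplane $c_{x,i}=c_{x,i+1}$ is a wall, because the equation of a wall involves the weights at every point. The case $s=1$ is deduced in Section 6.

### 3.1. Specialization correspondences

**Proposition 3.1.** *The subspace $\mathcal H_{r,d}$ is independent of $c$, and $\bigoplus_d\mathcal H_{r,d}$ is $\mathcal W$-invariant.*

*Proof.* Choose generic numbers $\xi_{x,i}$ with sum zero. Let $\mathcal X(c,\xi)\to\mathbb A^1$ be the family whose fibre over $u$ parametrizes $c$-stable pairs $(W,\varphi)$ with residues preserving the flags and acting on $L_{x,i}$ by $u\xi_{x,i}$. Its fibre over $0$ is $\mathsf H(c)$, and its Hitchin map is proper [Yo].

The family is smooth. Indeed, the obstruction space for deformations with prescribed residues is dual to the scalar endomorphisms, and the obstruction is the sum of the residues.

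For $u\neq0$ the residue theorem excludes proper invariant subbundles, so stability is automatic. The flags are then determined by ordering the eigenvalues. Thus for $\sigma\in\Sigma_r^S$ and regular $c,c'$, reordering eigenlines identifies $\mathcal X(c,\xi)$ with $\mathcal X(c',\sigma\xi)$ over $u\neq0$.

Let $\Gamma$ be the closure of the graph. It lies in the fibre product over the Hitchin base, so its projections $\pi,\pi'$ are proper. Its special fibre satisfies $\pi_*[\Gamma_0]=[\mathsf H(c)]$.

For closed $Y\subset\mathsf N(c)$ and $a\in H_*(Y)$, let $\hat a\in H^*_Y(\mathsf H(c))$ be the Poincaré dual, and set
$$Ta=\pi'_*\big(\pi^*\hat a\cap[\Gamma_0]\big)\in H_*\big(\pi'(\pi^{-1}Y)\big).$$
For $D\in\mathbb D_{r,d}$, the class $(\pi'^*D-\pi^*\sigma^*D)\cap[\Gamma]$ vanishes away from $\Gamma_0$, so it is pushed forward from $\Gamma_0$. Its intersection with the principal divisor $u=0$ is therefore zero. The projection formula now gives $\int_{Ta}D=\int_a\sigma^*D$, that is,
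$$Ta=\sigma a\quad\text{in }\mathbf V_{r,d}.\tag{4}$$
This proves independence of $c$ and invariance under permutations. Invariance under Hecke modifications is immediate. ∎

### 3.2. Brackets as projective bundles

Let $B_{r,d}$ be the span of the classes $D\cap[a_1,a_2]$, over all decompositions, all $a_k\in\mathcal H_{r_k,d_k}$ and all $D\in\mathbb D_{r,d}$. By (3) and Proposition 3.1, $\bigoplus_dB_{r,d}$ is $\mathcal W$-invariant. (In rank one the proposition is trivial.)

Let $\bar c$ lie on exactly one wall. Let $c$ be a nearby regular weight, and order the two parts so that the first has smaller $c$-slope. Denote by $U\subset\mathsf H(c)$ the open set of $\bar c$-stable objects.

**Proposition 3.2.** *We have $\langle\mathsf N(c)\setminus U\rangle\subset B_{r,d}\subset\mathcal H_{r,d}$.*

*Proof.* The restrictions of $\bar c$ to the two parts are regular. Let $\mathsf H_1,\mathsf H_2$ be the corresponding Higgs moduli spaces. Objects $E_k\in\mathsf H_k$ are stable, of equal slope, and not isomorphic. So $\mathrm{Hom}(E_2,E_1)$ and $\mathrm{Ext}^2(E_2,E_1)=\mathrm{Hom}(E_1,E_2)^\vee$ vanish in the category of Higgs bundles.

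Hence the spaces $\mathrm{Ext}^1(E_2,E_1)$ form a vector bundle. By the deformation complex and Serre duality, its class is $-\Theta$. Let $f:\mathbb P\to\mathsf H_1\times\mathsf H_2$ be its projectivization, and let $\zeta=c_1(\mathcal O(1))$.

A subobject which $c$-destabilizes an extension $0\to E_1\to E\to E_2\to0$ has the same $\bar c$-slope as $E$. It must then have the type of $E_2$, and so it splits the extension. Thus there is a morphism $\mathbb P\to\mathsf H(c)$. By Jordan–Hölder filtrations its image is $\mathsf H(c)\setminus U$, and $\mathsf N(c)\setminus U$ is the image of the projective variety $\mathbb P|_{\mathsf N_1\times\mathsf N_2}$.

The universal extension has graded pieces $E_1(1)$ and $E_2$, so $D$ pulls back to $D(\zeta)$. The projective bundle formula gives
$$f_*D(\zeta)=\operatorname{Res}_z\frac{D(z)}{e(z)^{2g-2+s}}.$$
By (1), the class $f^!(a_1\times a_2)$ maps to $\pm[a_1,a_2]$. The classes $\zeta^k\cap f^!(a_1\times a_2)$ span $H_*(\mathbb P)$, and by (2) they map to $B_{r,d}$. This proves the first inclusion.

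It also shows that the brackets for this decomposition lie in $\mathcal H_{r,d}$, which is closed under cap products. By (3), it remains to find for each $(r_1,r_2)$ one decomposition whose wall meets the space of weights. Take $d_1=d_2=0$, and let $J_1^x$ consist of the first $r_1$ indices at $p$ and of the last $r_1$ indices at the other points. The difference of the slopes takes both signs, so it vanishes somewhere. ∎

Let $\mathcal N_{r,d}$ be the stack of all nilpotent parabolic Higgs bundles. For a closed substack $\mathcal Y$, write $\mathcal Y(c)\subset\mathsf N(c)$ for its stable locus.

**Corollary 3.3.** *The subspace $\langle\mathcal Y(c)\rangle+B_{r,d}$ is independent of the regular weight $c$.*

*Proof.* It suffices to treat $c,c'$ on the two sides of a weight $\bar c$ as above. Take $\sigma=1$ in the construction of $\Gamma$. If $(y,y')\in\Gamma_0$ and $y'$ is $\bar c$-stable, then $y=y'$, because stability is open and $\mathcal X(c,\xi)$ is separated. So $T$ sends classes supported on $\mathcal Y(c)$ to classes supported on $\mathcal Y(c')\cup(\mathsf N(c')\setminus U)$. Apply (4) and Proposition 3.2, then exchange $c$ and $c'$. ∎

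### 3.3. Simple reflections

Let $c$ be close to a generic point of the hyperplane $c_{p,i}=c_{p,i+1}$. Then stability does not involve $F_i=F_i^p$. Put $\Pi=F_{i+1}/F_{i-1}$. The residue acts on $\Pi$ through a map $\nu:L_{p,i+1}\to L_{p,i}$.

Where $\nu=0$, we may replace $F_i/F_{i-1}$ by any line of $\Pi$. We call the resulting Higgs bundles *variations*. Since $\mathsf H(c)$ has trivial canonical bundle, none of its components is covered by complete rational curves. So $\mathsf D=\{\nu=0\}$ is a Cartier divisor.

Let $\pi:\mathbb P(\Pi)|_{\mathsf D}\to\mathsf D$ be the projection, and let $\pi':\mathbb P(\Pi)|_{\mathsf D}\to\mathsf H(c)$ send a line to the corresponding variation.

**Lemma 3.4.** *Let $\sigma_i$ be the transposition $(i,i+1)$ at $p$. For $a\in H_*(Y)$ with $Y\subset\mathsf N(c)$ closed,*
$$\sigma_ia-a=\pi'_*\pi^!(\mathsf D\cdot a)\quad\text{in }\mathbf V_{r,d}.$$

*Proof.* Take $c'=c$ and $\sigma=\sigma_i$ in Proposition 3.1. Over $\mathcal X(c,\xi)$, the endomorphism $\operatorname{Res}_p\varphi-u\xi_{p,i+1}$ of $\Pi$ takes values in $L_{p,i}$. The lines which it kills are cut out in $\mathbb P(\Pi)$ by the local equation
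$$u(\xi_{p,i}-\xi_{p,i+1})\,y_0+\nu y_1=0.$$
This divisor has no component in $u=0$, so it is $\Gamma$. Its special fibre is the sum of the diagonal $\{y_1=0\}$ and $\mathbb P(\Pi)|_{\mathsf D}$. Now use (4). ∎

## 4. The nilpotent cone

Let $\mathcal C\to C$ be the root stack of order $r$ along $S$, with canonical bundle $\omega$. A parabolic Higgs bundle is a vector bundle $E$ on $\mathcal C$ with a map $\varphi:E\to E\otimes\omega$. The category of coherent sheaves on $\mathcal C$ is hereditary and has Serre duality.

### 4.1. Coherent sheaves on the root stack

The *tautological classes* of a family $\mathcal T$ of sheaves on $\mathcal C$ are defined as follows. Push forward the twists $\mathcal T(\sum k_xx/r)$ to $C$, and take polynomials in the Künneth components of their Chern characters.

**Lemma 4.1.** *Let $\mathcal U$ be a finite type open substack of the stack of coherent sheaves on $\mathcal C$ of a fixed numerical class. Its pure cohomology consists of tautological classes.*

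*Proof.* We induct on the maximal length of the torsion at $S$ of a sheaf in $\mathcal U$.

The locus with no torsion at $S$ is open in a partial flag bundle over an open substack of the stack of coherent sheaves on $C$. The cohomology of that stack is tautologically generated [He], so the lemma holds for this locus.

Its complement is covered by the images of finitely many proper maps $\mathcal Z_O\to\mathcal U$. Here $O$ is a simple sheaf supported over $S$, and $\mathcal Z_O$ parametrizes sheaves $T\in\mathcal U$ with a subsheaf isomorphic to $O$. By Section 2.4, it suffices to show that pure classes on $\mathcal Z_O$ have tautological pushforwards.

Put $T'=T/O$. The stack $\mathcal Z_O$ is open in the vector bundle stack of extensions over $B\mathbb G_m\times\mathcal U'$, where the induction hypothesis applies to $\mathcal U'$. So it is smooth, of dimension
$$-1-\chi(T',T')-\chi(T',O)=\dim\mathcal U+\chi(O,T)-1.$$
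Its pure cohomology is generated by the class $\zeta$ from $B\mathbb G_m$ and the tautological classes of $T'$. Equivalently, it is generated by $\zeta$ and the tautological classes of $T$.

Represent $\mathrm{RHom}(O,\mathcal T)$ by a complex of vector bundles $A^0\to A^1$. Then $\mathcal Z_O\subset\mathbb P(A^0)$ is the zero locus of a section of $A^1(1)$, and we have just seen that it has the expected dimension. Hence the pushforward of $\zeta^k$ is, up to sign, a Chern class of $A^1-A^0$. This class is tautological, because $O$ is resolved by two line bundles of the form $\mathcal O(\sum k_xx/r)$. ∎

### 4.2. Kernel strata

For nilpotent $\varphi$, put $K_j=\ker\varphi^j$. The *type* $\kappa$ of $(E,\varphi)$ records the ranks, degrees and index sets of all the $K_j$.

Let $\mathcal N_\kappa$ be the stack of flags of subbundles of type $\kappa$ together with a Higgs field such that $\varphi(K_j)\subset K_{j-1}\otimes\omega$ and the induced maps
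$$G_{j+1}\to G_j\otimes\omega\qquad(G_j=K_j/K_{j-1},\ j\geq 1)$$
are injective in each member of the family. The flag is recovered from $\varphi$, also in families, and $\mathcal N_\kappa$ is the locally closed substack of objects of type $\kappa$. Let $\mathsf N_\kappa\subset\mathsf N(c)$ be its stable locus.

**Proposition 4.2.** *If $\mathsf N_\kappa$ is not empty, it is smooth and connected of dimension $n$. For any choice of universal family, its pure cohomology is generated by the $t_{x,i}$ and the Künneth components of the Chern characters of the bundles on $C$ underlying the $K_j$.*

*Proof.* Let $T_j=\operatorname{coker}(G_{j+1}\to G_j\otimes\omega)$. We rebuild $(E,\varphi)$ from $T_1$ and the quotient Higgs bundle $Q=E/K_1$, whose Higgs field has kernel $G_2$.

First choose an extension $0\to G_2\to G_1\otimes\omega\to T_1\to0$ with $G_1$ locally free. These choices form an open substack of a vector bundle stack of relative dimension $-\chi(T_1,G_2)$.

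Next let $I=Q/G_2\subset Q\otimes\omega$ be the image of the Higgs field of $Q$. Pushing out $0\to G_2\to Q\to I\to0$ gives an extension $\epsilon$ of $I$ by $G_1\otimes\omega$. To give $(E,\varphi)$ is to give an extension $E\otimes\omega$ of $Q\otimes\omega$ by $G_1\otimes\omega$, together with an identification of its restriction to $I$ with $\epsilon$. Since $\mathrm{Ext}^2$ vanishes, these data form a torsor under a vector bundle stack, of relative dimension $-\chi\big((Q\otimes\omega)/I,\,G_1\otimes\omega\big)$.

By induction, $\mathcal N_\kappa$ is obtained from the product of the stacks of the $T_j$ by such torsors and open embeddings. So it is smooth. Since $[T_1]+[(Q\otimes\omega)/I]=[E\otimes\omega]-[Q]$, its dimension is
$$-\chi(Q,Q)-\chi(E,G_1)+\chi(Q,G_1\otimes\omega)=-\chi(E,E)=n-1.$$
Removing scalar automorphisms gives $\dim\mathsf N_\kappa=n$.

The torsors do not change cohomology, and open restriction is surjective on pure cohomology. By Lemma 4.1, the tautological classes of the $T_j$ therefore generate the pure cohomology of $\mathsf N_\kappa$. They are polynomials in the stated classes. In degree zero this gives connectedness. ∎

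### 4.3. Ordering the strata

For $k\in\{0,\dots,r\}^S$, let $V(k)=\ker\big(V\to\bigoplus_xV_x/F^x_{k_x}\big)$ and $K_j(k)=\ker(\varphi^j|_{V(k)})$. The ranks and degrees of these sheaves determine the type. Define integers
$$\rho(\kappa)=\sum_{j=1}^r(r-\operatorname{rk}K_j),\qquad b(\kappa)=\sum_{j=1}^r\ \sum_{k\in\{1,\dots,r\}^S}\big(r\deg K_j(k)-\operatorname{rk}K_j\cdot\deg V(k)\big).$$
Write $\kappa'\prec\kappa$ if $\rho(\kappa')<\rho(\kappa)$, or if $\rho(\kappa')=\rho(\kappa)$ and $b(\kappa')>b(\kappa)$.

The summands of $b$ take the same value at $k_x=0$ and $k_x=r$. So $\rho$ and $b$ are invariant under Hecke modifications.

Under specialization the ranks of the $K_j$ can only increase. If they stay constant, each $\deg K_j(k)$ can only increase. Hence the union $\mathsf N_{\prec\kappa}$ of the strata preceding $\kappa$ is closed, and it contains $\overline{\mathsf N}_\kappa\setminus\mathsf N_\kappa$.

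Finally, if $b(\kappa)$ exceeds a constant depending only on $r$ and $s$, then some $K_j$ destabilizes for all weights. We may therefore induct along $\prec$, treating all degrees $d$ at once.

## 5. Proof of the generation theorem

Put
$$\mathcal H'_{r,d}=B_{r,d}+\langle M(c)\rangle\subset\mathcal H_{r,d}.$$
By Proposition 4.2 for $\varphi=0$, we have $\langle M(c)\rangle=\mathbb D_{r,d}\cap[M(c)]$.

By Corollary 3.3 for the zero section, $\mathcal H'_{r,d}$ does not depend on $c$. It follows that $\bigoplus_d\mathcal H'_{r,d}$ is $\mathcal W$-invariant. Indeed, Hecke modifications permute the spaces $M(c)$. For a simple reflection at any point of $S$, choose $c$ as in Section 3.3. Variations of points of $M(c)$ lie in $M(c)$, so Lemma 3.4 shows that the reflection preserves $\langle M(c)\rangle$.

**Theorem 5.1.** *We have $\mathcal H_{r,d}=\mathcal H'_{r,d}$.*

*Proof.* Finitely many strata meet $\mathsf N(c)$. So it suffices to prove $\langle\overline{\mathsf N}_\kappa\rangle\subset\mathcal H'$ for all $\kappa$ and all regular $c$. This holds when $\rho(\kappa)=0$. Let $\rho(\kappa)>0$, and assume the claim for all preceding types, so that
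$$\langle\mathsf N_{\prec\kappa}\rangle\subset\mathcal H'.\tag{5}$$

*Step 1: choice of a reflection.* Let $w(i)$ be the least $j$ such that $i$ lies in the index set of $K_j$ at $p$. Since $\varphi\ne0$, the function $w$ is not constant. Hecke modifications rotate it, so we may assume that $w(i)>w(i+1)$ for some $i<r$.

By Corollary 3.3, applied to the closure of $\mathcal N_\kappa$, it is enough to treat one regular weight. We choose $c$ as in Section 3.3, and we may assume $\mathsf N_\kappa\neq\emptyset$.

Let $\kappa'$ be obtained from $\kappa$ by exchanging $i$ and $i+1$ in the index sets at $p$. This raises $\deg K_j(k)$ by one when $k_p=i$ and $w(i+1)\le j<w(i)$, and changes no other rank or degree. So $\kappa'\prec\kappa$.

*Step 2: comparison of the two strata.* At a point of $\mathsf N_\kappa$, consider the image of $K_j\cap F_{i+1}$ in $\Pi$. It is zero for $j<w(i+1)$ and all of $\Pi$ for $j\geq w(i)$. For the remaining $j$ it is a single line $\ell\neq F_i/F_{i-1}$.

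The residue is nilpotent on $\Pi$ and preserves both lines. Hence $\nu=0$. The variation given by $\ell$ has type $\kappa'$, and all other variations have type $\kappa$. Conversely, every nontrivial variation of a point of $Z=(\mathsf N_{\kappa'}\cap\mathsf D)_{\rm red}$ has type $\kappa$.

Thus $\pi'$ identifies $\mathsf N_\kappa$ with the complement of the tautological section in $\mathbb P(\Pi)|_Z$. Denote this $\mathbb A^1$-bundle by $f:\mathsf N_\kappa\to Z$. By Proposition 4.2, $Z$ is irreducible of dimension $n-1$, while $\mathsf N_{\kappa'}$ is smooth of dimension $n$. Therefore
$$\mathsf D\cdot[\mathsf N_{\kappa'}]=\mu[Z]\qquad\text{with }\mu>0.$$

*Step 3: lifting a class.* Let $a\in P_*(\overline{\mathsf N}_\kappa)$. Its restriction to $\mathsf N_\kappa$ is $\theta\cap[\mathsf N_\kappa]$ for a pure cohomology class $\theta$.

Use on $\mathsf N_\kappa$ the universal family obtained by variation from that on $Z$. The bundles underlying the $K_j$ are then pulled back from $Z$. So are the $L_{x,k}$, with $L_{p,i}$ and $L_{p,i+1}$ exchanged, because $\Pi=\ell\oplus F_i/F_{i-1}$. All these bundles extend from $Z$ to $\mathsf N_{\kappa'}$.

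By Proposition 4.2, we can write $\theta=f^*(\theta'|_Z)$ for a pure class $\theta'$ on $\mathsf N_{\kappa'}$. Choose $a'\in P_*(\overline{\mathsf N}_{\kappa'})$ extending $\theta'\cap[\mathsf N_{\kappa'}]$, and put
$$a''=\pi'_*\pi^!(\mathsf D\cdot a').$$
By (5), $a'$ maps to $\mathcal H'$. By Lemma 3.4 and $\mathcal W$-invariance, so does $a''$.

*Step 4: the support of $a''$.* Let $y$ be a variation of a point $y'\in\overline{\mathsf N}_{\kappa'}\cap\mathsf D$. We claim that $y\in\mathsf N_\kappa\cup\mathsf N_{\prec\kappa}$.

Variation does not change $\rho$, so we may assume that the kernels of $y$ have the ranks prescribed by $\kappa$. Fix $j$ and the indices $k_x$ for $x\neq p$, and let $\delta(k_p)=\deg K_j(k)$. For $k_p\neq i$, semicontinuity gives
$$\delta_y(k_p)=\delta_{y'}(k_p)\geq\delta_{\kappa'}(k_p)=\delta_\kappa(k_p).$$
Consecutive values of $\delta$ differ by $0$ or $1$. Hence
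$$\delta_y(i)\geq\max\{\delta_y(i-1),\,\delta_y(i+1)-1\}\geq\max\{\delta_\kappa(i-1),\,\delta_\kappa(i+1)-1\}=\delta_\kappa(i).$$
The last equality holds because, in type $\kappa$, an index set which contains $i$ also contains $i+1$.

So every degree for $y$ is at least the corresponding degree for $\kappa$. Either $y$ has type $\kappa$, or its value of $b$ is larger. This proves the claim.

*Step 5: conclusion.* If $y$ has type $\kappa$, then $y'$ has type $\kappa$ or $\kappa'$ by Step 2. The first case is impossible, since $\overline{\mathsf N}_{\kappa'}\subset\mathsf N_{\prec\kappa}$. So $y'\in Z$.

Therefore the restriction of $a''$ to $\mathsf N(c)\setminus\mathsf N_{\prec\kappa}$ is computed over $Z$ alone. It equals
$$f^!\big(\theta'\cap\mu[Z]\big)=\mu\,\theta\cap[\mathsf N_\kappa].$$
Thus $\mu a-a''$ is supported on $\mathsf N_{\prec\kappa}$. By (5) and Step 3, $a$ maps to $\mathcal H'$. ∎

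*Proof of Theorem A for $s\geq2$.* Part (1) is Proposition 3.1. In rank one, $\mathsf H$ is the cotangent bundle of the Picard variety, so $\mathcal H_{1,d}=\mathbb D_{1,d}\cap[M_{1,d}]$. Part (2) follows by induction on $r$ from Proposition 3.2 and Theorem 5.1.

For (3), the nilpotent cone has pure dimension $n$. So $\mathcal H_{r,d}$ lies in degrees at most $2n$, and the components give a basis in degree $2n$. Since $n=n_1+n_2+m-1$, a homogeneous class $D\cap[a_1,a_2]$ has degree $2n$ exactly when $D$ is a scalar and both $a_k$ have top degree. The same induction applies. ∎

## 6. Forgetting flags

Let $S'=S\sqcup\{x\}$ and $\Delta=\prod_{i<j}(t_{x,j}-t_{x,i})$. As in [Mo, §5], define $\Omega:\mathbf V^{S'}_{r,d}\to\mathbf V^S_{r,d}$ by
$$\int_{\Omega a}D=\int_a\Delta D.$$
Since $\Delta(z)=\pm\Delta_1\Delta_2\,e(z)$, formula (1) gives $\Omega[a_1,a_2]=\pm[\Omega a_1,\Omega a_2]$.

**Lemma 6.1.** *Let $c$ be regular for $S$, which may be empty. Extend it to $c'$ by nearly equal weights at $x$. Then $\Omega$ maps $H_*(\mathsf H^{S'}(c'))$ onto $H_*(\mathsf H^S(c))$.*

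*Proof.* The residue at $x$ is a section of a vector bundle on $\mathsf H^{S'}(c')$ with Euler class $\pm\Delta$. Its zero locus is the full flag bundle $f:\mathrm{Fl}\to\mathsf H^S(c)$. So $\Delta\cap a$ comes from $H_*(\mathrm{Fl})$, which gives one inclusion. The other follows from $\Omega(f^!a)=r!\,a$. ∎

*Proof of Theorem A for $s=1$.* Add a second point $x$. By Lemma 6.1, $\mathcal H^S=\Omega\mathcal H^{S'}$. So $\mathcal H^S$ is independent of $c$ and closed under brackets.

Since $M^{S'}(c')$ is a flag bundle over $M^S(c)$, we have $\Omega\langle M^{S'}(c')\rangle\subset\mathbb D_{r,d}\cap[M^S(c)]$.

For a polynomial $h$ in the classes $t_{x,k}-t_{p,1}$, write $h(z)=\sum z^l\,h_1\otimes h_2$. By (1) and (2),
$$\Omega\big(h\cap[a_1,a_2]\big)=\sum\pm(t_{p,i}-t_{p,j})^l\cap\big[\Omega(h_1\cap a_1),\,\Omega(h_2\cap a_2)\big].$$
These polynomials generate $\mathbb D^{S'}$ as a module over $\mathbb D^S$, so $\Omega B^{S'}\subset B^S$. Hence Theorem 5.1 holds for $S$, and Theorem A follows as before. ∎

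*Proof of Corollary B.* By Theorem 5.1, $D$ vanishes on $\mathsf H(c)$ if and only if it annihilates $\langle M(c)\rangle$ and $B_{r,d}$. The first condition says that $D$ vanishes on $M(c)$.

By (1) and (2), the second implies that $\operatorname{Res}_z z^kD(z)/e(z)^{2g-2+s}=0$ in $H^*(\mathsf H_1\times\mathsf H_2)$ for all $k\ge0$. As $e(z)$ is monic, this is the stated divisibility. Conversely, divisibility passes to all multiples of $D$, so it implies that $D$ annihilates $B_{r,d}$. ∎

For $S=\emptyset$ and $\gcd(r,d)=1$, Lemma 6.1 shows that $D$ vanishes on the Higgs moduli space if and only if $\Delta D$ satisfies the criterion of Corollary B with one marked point.

We now define $\mathfrak h_{r,d}=\Omega\mathcal H^{\{p\}}_{r,d}$ for all $r$ and $d$. By Theorem A, $\mathfrak h$ is a Lie subalgebra.

**Proposition 6.2.** *The part of $\mathfrak h_{r,d}$ of degree $2n_0$ is $\mathfrak g_{r,d}$.*

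*Proof.* By Theorem A(3), these top degree parts form the Lie algebra generated by the classes $\Omega[M_{r,d}(c)]$. By [Mo, §§5.3–5.4], the difference $r!\,[M_{r,d}]-\Omega[M_{r,d}(c)]$ is a combination of iterated brackets of classes $\Omega[M_{r',d'}(c')]$ with $r'<r$. By induction on the rank, the two families generate the same Lie algebra. ∎

Together with Lemma 6.1, this proves Theorem C(3).

*Proof of Corollary D.* The classes satisfying the Virasoro constraints are the primary states. They form a Lie subalgebra, which contains every $[M_{r,d}(c)]$ and $[M_{r,d}]$ by [Mo, §9]. By Theorems A(3) and C(3), it contains $[\Lambda]$. ∎

## 7. The Chern filtration and Kac polynomials

Let $S=\{p\}$, and put $\mathsf A=H^*(\mathsf H(c))=\mathcal H_{r,d}^\vee$. Proposition 3.1 and Lemma 6.1 show that $\Sigma_r$ acts on $\mathsf A$, and that $\tau_{p,1}$ identifies the rings for consecutive degrees. In particular, the subring $R\subset\mathsf A$ generated by the $t_i-t_j$ does not depend on $d$ or $c$.

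### 7.1. Comparison with a quiver variety

For a generic traceless diagonal matrix $\xi$, let
$$X=\Big\{(A_k,B_k)\in\mathfrak{gl}_r^{2g}:\sum_k[A_k,B_k]=\xi\Big\}\Big/\,\mathbb T,$$
where $\mathbb T$ is the diagonal torus of $\mathrm{PGL}_r$. This is a smooth quiver variety of dimension $2n$, and its principal $\mathbb T$-bundle defines classes $t_i-t_j$. We use three known results.

(a) These classes generate $H^*(X)$, by Kirwan surjectivity [MN].

(b) We have $\dim H^*(X)=\dim\mathsf A^{2n}$. Indeed, by [HLV1] and [Me], the compactly supported Poincaré polynomials of $X$ and $\mathsf H(c)$ are $t^{2n}\mathbb H(0,t)$ and $t^{2n}\mathbb H(-1,t)$. Here $\mathbb H$ is a polynomial with $\mathbb H(z,w)=\mathbb H(w,z)=\mathbb H(-z,-w)$. So both dimensions equal $\mathbb H(0,1)$.

(c) By [HLV2, §1] and Poincaré duality, the Weyl group action permuting the $t_i$ satisfies
$$\sum_k\dim H^{2k}(X)^{\rm sgn}\,q^{n-k}=A_{g,r}(q).$$

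**Proposition 7.1.** *There are $\Sigma_r$-equivariant isomorphisms $\mathrm{gr}^C_{2n-k}\mathsf A^{2n}\cong R^{2k}\cong H^{2k}(X)$.*

*Proof.* The cohomological degree of a generator lies between its Chern degree and twice its Chern degree. The upper bound is attained only by the $t_i$ and the $\mathrm{ch}_k(\mathsf{pt})$. So $\mathrm{gr}^C_k\mathsf A^{2k}=R^{2k}$, and Theorem 2.1 gives the first isomorphism. It is equivariant because $\eta$ is invariant modulo $C_1$. In particular, $\dim R=\dim H^*(X)$ by (b).

Take $\xi$ purely imaginary, and consider for small real $\varepsilon$ the equation
$$\varepsilon^{-2}\log\prod_k e^{\varepsilon A_k}e^{\varepsilon B_k}e^{-\varepsilon A_k}e^{-\varepsilon B_k}=\xi.$$
At $\varepsilon=0$ it becomes the equation of $X$, and the left side is a submersion to $\mathfrak{sl}_r$ along its solutions. So every compact cycle in $X$ deforms, together with its $\mathbb T$-bundle, into the character variety with local monodromy $e^{\varepsilon^2\xi}$.

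Nonabelian Hodge theory [Si, Ko] identifies this character variety with some $\mathsf H(c)$, and the monodromy eigenlines with the $L_{p,i}$. Hence a polynomial which vanishes in $R$ vanishes on $X$. By (a), we obtain an equivariant surjection $R\to H^*(X)$. The dimensions agree, so it is an isomorphism. ∎

### 7.2. Proof of Theorem C

Normalize the universal bundle by $\mathrm{ch}_1(\mathsf{pt})=0$. The antisymmetrization of a polynomial of degree $k$ in the $t_i$ is $\Delta$ times a symmetric polynomial of degree $k-\binom r2$. So multiplication by $\Delta$, which is dual to $\Omega$, identifies $\mathfrak h_{r,d}^\vee$ with $\mathsf A^{\rm sgn}$ and carries $C_m$ onto $C_{m+\binom r2}\cap\mathsf A^{\rm sgn}$.

By Propositions 6.2 and 7.1,
$$\mathrm{gr}^C_m\,\mathfrak g_{r,d}^\vee\cong H^{2k}(X)^{\rm sgn},\qquad k=2n-m-\tbinom r2.$$
Since $n-k=m-n_0$, part (1) follows from (c).

Finally, $\tau_{p,1}$ changes each nonconstant generator only by terms of lower Chern degree. It therefore induces a $\Sigma_r$-equivariant isomorphism between the rings $\mathrm{gr}^C\mathsf A$ for degrees $d$ and $d-1$. Taking sign components shows that the graded dimension of $\mathfrak h_{r,d}$ is independent of $d$. With Proposition 6.2, this proves (2). ∎
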